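# Is Robust Estimation as Hard as Certification?

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a distribution on $\mathbb R^d$ has bounded $p$-th moments, its mean can be estimated to error $O(\delta^{1-1/p})$ in the presence of a $\delta$-fraction of outliers. When the covariance is unknown, the known efficient algorithms with dimension-independent error below $\sqrt\delta$ need a certificate of the moment bound. Finding such certificates is small-set-expansion hard, and Hopkins and Li offered this as evidence that estimation is hard too.

We give quasi-polynomial-time algorithms that exploit bounded $p$-th moments, for every even $p\ge4$, with no certificate and no other assumption on the noise. We attain the optimal error $O(\delta^{1-1/p})$ when the outliers are produced by independent shifts in an unknown subspace of polylogarithmic dimension. We also learn the means of a balanced mixture of $K\le\operatorname{polylog} d$ translates of an unknown distribution to error $O(K^{1/p})$. For $p=4$ the components need only share an unknown covariance.

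Both results come from an algorithm for maximizing polynomials on the sphere. It finds a metastable state of a many-particle operator, even when spurious states dominate the top of the spectrum. The case of arbitrary outliers remains open.

## 1 Introduction

In robust mean estimation we receive samples from a distribution $D$ on $\mathbb R^d$, mixed with a $\delta$-fraction of outliers, and must approximate the mean $\mu$ of $D$ in Euclidean norm. Say that $D$ has *bounded $p$-th moments* if $\mathbb E_{X\sim D}\langle X-\mu,u\rangle^p\le1$ for every unit vector $u$. The best possible error is then $\Theta(\delta^{1-1/p})$. For $p=2$ it is attained in polynomial time [DKK+17, SCV18].

For larger $p$, the algorithms of [HL18, KSS18] attain this error when the moment bound has a low-degree sum-of-squares proof. Under the Small-Set Expansion Hypothesis, certifying moment bounds to within any constant factor is NP-hard [BBH+12, HL19]. Hopkins and Li [HL19] concluded that these methods cannot handle all distributions with bounded moments, and asked whether any polynomial-time algorithm beats $\sqrt\delta$ for that class. Behind their question is a more basic one:

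> Can an efficient algorithm make use of a moment bound that it cannot certify?

**Contributions.** We show that it can, in quasi-polynomial time. Suppose that $X=Y+Z$, where $Y$ lies in an unknown low-dimensional subspace and $Z$ is independent noise with bounded $p$-th moments. We find a low-dimensional subspace outside of which $X$ has $p$-th moments $O(1)$. The law of $Z$ is unknown and arbitrary. It may, for instance, be a distribution produced by the reductions in [BBH+12, HL19]. Robust mean estimation under low-dimensional shifts and learning mixtures of translates both follow.

This does not settle the question of Hopkins and Li, which allows arbitrary outliers and asks for polynomial time. It does give natural problems where certification is hard for the class of noise distributions and optimal estimation is still possible in quasi-polynomial time.

**Why the usual relaxation is not enough.** To maximize a form $q(v)=\langle v^{\otimes t},Qv^{\otimes t}\rangle$, one can average $Q$ over the $t$-subsets of $k$ tensor factors. This gives an operator $H$ with $\langle v^{\otimes k},Hv^{\otimes k}\rangle=q(v)$. With worst-case noise, the top eigenvectors of $H$ may be unrelated to every good $v$, and their eigenvalues may far exceed the optimum.

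We use a different part of the spectrum. The tensors close to $v^{\otimes k}$, for nearly optimal $v$, form a *well* surrounded by tensors of smaller value. The well therefore contains very accurate approximate eigenvectors of $H$. We perturb $H$ at random polylogarithmically many times and guess how one of these approximate eigenvalues moves. Filtering by the guessed values keeps our approximate eigenvector and removes spurious ones at a geometric rate.

**Open problems.** Section 6 describes what stands between these results and arbitrary outliers.

### 1.1 Related Work

**Robust statistics.** Efficient high-dimensional robust estimation began with [DKK+16, LRV16]. Moment certificates are now known for all sub-Gaussian [DHPT24] and log-concave [Sto26] distributions. For general distributions, Hopkins and Tiegel [HT26] give certificates that lose a factor $d^{1/4-1/(2p)}$, which then appears in the error. Their estimator tolerates arbitrary outliers. Second-moment methods cluster balanced mixtures at separation $\sqrt K$ [DKK+22]. Mean-shift contamination has been studied for a known noise law, such as a standard Gaussian [DIKP25]. In our setting even the covariance of the noise is unknown. If it were known, principal component analysis would reveal the hidden subspace.

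**Optimization over the sphere.** Maximizing $q$ is a form of the best separable state problem [HM13]. The published general algorithms for constant accuracy take time $\exp(d^{\Omega(1)})$ [BKS17, JWX26]. Quasi-polynomial algorithms are known for one-way LOCC measurements [BCY11], and more recently when both $Q$ and its partial transpose are bounded [QdF26]. We have no bound on the partial transpose. Operators like $H$ are used for tensor PCA with random noise in [WEM19, Has20], where the top of the spectrum does carry the signal.

**Techniques.** Lemma 2.2 adapts the proof of the quantum de Finetti theorem in [CKMR07]. Lemma 3.2 is a Bogoliubov-type expansion, as in [LNSS15], and Lemma 3.5 is an Agmon-type decay estimate [Agm82]. Section 4 combines spectral averaging [Weg81] with the potential argument from Aaronson's simulation of quantum advice [Aar05]. Liu and Li [LL22] used polynomials like those of Section 5 for clustering, with sample access to the noise.

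### 1.2 Results

Throughout, $p=2t\ge4$ is a fixed even integer, and implied constants and polynomials may depend on $p$. We take $d,R\ge2$ and $r\ge1$. All algorithms are randomized and succeed with probability at least $9/10$. We count operations on real numbers, with Gaussian sampling and eigendecomposition as primitives.

#### 1.2.1 Robust mean estimation

**Theorem 1.1.** *Let $D$ have mean $\mu$ and bounded $p$-th moments, and let $\delta\le1/4$. Let $y$ be a random vector that lies in an unknown $r$-dimensional subspace and is zero with probability at least $1-\delta$. Suppose $\|\mu\|,\|y\|\le R$. Given $\operatorname{poly}(d,R,1/\delta)$ samples of $X'+y$, where $X'\sim D$ is independent of $y$, one can find $\hat\mu$ with*
$$\|\hat\mu-\mu\|\le O(\delta^{1-1/p})$$
*in time $\operatorname{poly}(1/\delta)\exp(\operatorname{poly}(r,\log dR))$.*

The error is optimal in this model. Put $\Delta=\delta^{-1/p}/2$, and consider the law on $\mathbb R$ with mass $1-\delta$ at $-\delta\Delta$ and mass $\delta$ at $(1-\delta)\Delta$. It has mean $0$ and bounded $p$-th moments. It is also a contaminated point mass at $-\delta\Delta$.

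#### 1.2.2 Mixtures

**Theorem 1.2.** *Consider a mixture of $K$ distributions with weights at least $\alpha$, means of norm at most $R$, and bounded $p$-th moments. Suppose the components have the same unknown central moments up to order $p/2$. From $\operatorname{poly}(d,R,1/\alpha)$ samples, in time $\operatorname{poly}(1/\alpha)\exp(\operatorname{poly}(K,\log dR))$, one can find a set of at most $K$ points within Hausdorff distance $O(\alpha^{-1/p})$ of the set of means.*

Mixtures of translates satisfy the equal-moments hypothesis for every $p$. For $p=4$ it asks only for a common covariance.

#### 1.2.3 Finding all directions of large moment

Both theorems follow from one that needs neither independence nor exactly equal moments.

**Definition 1.3.** A random vector $X\in\mathbb R^d$ is an *$(r,R)$-model* if there is a latent variable $\omega$ such that $Y=\mathbb E[X\mid\omega]$ and $Z=X-Y$ satisfy the following.

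1. $Y$ lies in a fixed subspace of dimension at most $r$, and $\|Y\|\le R$.
2. $Z$ has bounded $p$-th moments.
3. For $2\le j\le t$, the $j$-th cumulant tensor of $Z$ given $\omega$ is always within Frobenius distance $r$ of a fixed tensor.

For $j=2,3$ the cumulant is the central moment.

**Theorem 1.4.** *Given $\operatorname{poly}(d,r,R)$ samples of an $(r,R)$-model $X$, one can find in time $\operatorname{poly}(R)\exp(\operatorname{poly}(r,\log d))$ a subspace $U$ of dimension $O(r^t\log R)$ such that*
$$\mathbb E\langle X-\mathbb EX,u\rangle^p\le O(1)\qquad\text{for every unit }u\perp U .$$

#### 1.2.4 Maximizing confined forms

Let $Q$ be a positive semidefinite operator on $(\mathbb C^d)^{\otimes t}$ supported on the symmetric subspace. Write $q(v)=\langle v^{\otimes t},Qv^{\otimes t}\rangle$ and $\mathrm{OPT}=\max_{\|v\|=1}q(v)$. Fix a sufficiently small constant $\eta>0$ depending only on $t$.

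**Definition 1.5.** $Q\ne0$ is *$(r,\Lambda)$-confined* if $\|Q\|\le\Lambda\cdot\mathrm{OPT}$ and there is a subspace $E\subseteq\mathbb C^d$ of dimension at most $r$ such that
$$\|Q^{1/2}(w\otimes u_2\otimes\cdots\otimes u_t)\|\le\eta\sqrt{\mathrm{OPT}}$$
for all unit $w\perp E$ and all unit $u_2,\dots,u_t$.

The last condition concerns product vectors only. It need not have a certificate, and $\eta$ does not shrink as $\Lambda$ grows.

**Theorem 1.6.** *Given $r$, $\Lambda$ and an $(r,\Lambda)$-confined $Q$, one can find a unit vector $x$ with $q(x)\ge\mathrm{OPT}/8$ in time $\exp(\operatorname{poly}(r,\Lambda,\log d))$.*

## 2 Preliminaries

The letters $c,C$ denote positive constants depending only on $t$. In Sections 2 and 3 they do not depend on $\eta$.

### 2.1 Symmetric tensors

Let $V=\mathbb C^d$, and let $\mathrm{Sym}^k(V)\subseteq V^{\otimes k}$ be the symmetric subspace. We call the $k$ tensor factors *particles*. If $O$ is a permutation-invariant operator on $s\le t$ particles, $\widehat O$ is its average over all $s$-subsets of the $k$ particles. For symmetric $\psi,\phi$ we have $\langle\psi,\widehat O\phi\rangle=\langle\psi,(O\otimes I)\phi\rangle$. The *marginal* of a density matrix $\sigma$ on $\mathrm{Sym}^k(V)$ is the $d\times d$ density matrix $\rho$ with $\operatorname{tr}\rho B=\operatorname{tr}\sigma\widehat B$ for all $B$. We write $\mathbf 1[\cdot]$ for spectral projectors.

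For a subspace $E$, let $P_E$ be its projector and let $N_E=k\widehat{P_E}$ count the particles in $E$. For a unit vector $v$, let $\mathcal N_v=k-N_{\mathbb Cv}$ count the *defects*, that is, the particles orthogonal to $v$. Put
$$A_v=vv^*+e^{-1}(I-vv^*),\qquad\text{so that}\qquad A_v^{\otimes k}=e^{-\mathcal N_v}.$$
We use the metric $\operatorname{dist}(v,v')=\|vv^*-v'v'^*\|$, the sine of the angle between the two lines. Since $\|A_{v'}^{-1}A_v\|\le1+3\operatorname{dist}(v,v')$, we have
$$\big\|\mathbf 1[\mathcal N_{v'}\ge xk]\,A_v^{\otimes k}\big\|\le\exp\big(-xk+3k\operatorname{dist}(v,v')\big). \tag{1}$$

### 2.2 Two estimates

Both lemmas are proved in Appendix A.

**Lemma 2.1.** *Let $b$ be a symmetric bilinear form on $V$ with $b(v,\cdot)=0$. Let $\chi\in\mathrm{Sym}^k(V)$ satisfy $\mathcal N_v\chi=n\chi$. Then contracting $b$ with two particles gives*
$$k(k-1)\|(b\otimes I)\chi\|^2\le\big(\|b\|_{\rm op}^2n^2+\|b\|_F^2n\big)\|\chi\|^2 .$$

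Now let $E$ have odd dimension $r$. For a unit vector $u\in E$, define the *fiber* $V_u=\mathbb Cu\oplus E^\perp$, with projector $P_u$. Let $du$ be the uniform probability measure on the unit sphere of $E$. For $\psi\in\mathrm{Sym}^k(V)$ put
$$\psi_u=g(N_E)P_u^{\otimes k}\psi\in\mathrm{Sym}^k(V_u),\qquad g(j)=\frac{j^{(r-1)/2}}{\sqrt{(r-1)!}} .$$
As $g$ is a polynomial, $g(N_E)$ changes any defect count $\mathcal N_v$ by at most $r$. Its norm is at most $k^r$.

**Lemma 2.2.** *Let $\psi\in\mathrm{Sym}^k(V)$ be a unit vector. Then $\int\|\psi_u\|^2du\le1$. If $k\ge Cr^2$ and $\|\mathbf 1[N_E<k/2]\psi\|\le1/k$, then for every $O$ on at most $t$ particles,*
$$\Big|\langle\psi,\widehat O\psi\rangle-\int\langle\psi_u,\widehat O\psi_u\rangle\,du\Big|\le C\|O\|\frac r{\sqrt k}.$$

## 3 A Metastable Well

Fix a confined $Q$, normalized so that $\mathrm{OPT}=1$, and let $H=\widehat Q$. Enlarging $E$ preserves Definition 1.5, and exhaustive search handles $d\le r+1$. So we may assume that $\dim E=r$ is odd. Set
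$$\beta=\frac{\eta^2}{\Lambda^2},\quad\theta=(\eta\beta)^4,\quad\varepsilon=\frac\theta{16},\quad\gamma=\frac\varepsilon{20},\quad k=\big\lceil(C_0r\Lambda\log d)^{C_0}\big\rceil,$$
where $C_0$ is large in terms of $t$ and $\eta$. A quantity is *negligible* if it is at most $\gamma/100$ once $C_0$ is large.

By polarization, $\|Q^{1/2}(u_1\otimes\cdots\otimes u_t)\|\le e^t$ for all unit vectors $u_i$. In particular $q$ is $C$-Lipschitz on the sphere.

### 3.1 A single fiber

The near-maximizers of $q$ may form a curved set of positive dimension. Within one fiber, however, a large maximum is isolated. Let $m(u)$ be the maximum of $q$ over unit vectors of $V_u$, and choose a maximizer $v_u$ measurably.

**Lemma 3.1.** *Suppose $m(u)\ge1/2$, and let $v=v_u$.*

*(a) $\operatorname{dist}(u,v)\le C\eta$.*

*(b) If $w\in V_u$ is a unit vector orthogonal to $v$, then $\langle v^{\otimes t},Q(w\otimes v^{\otimes(t-1)})\rangle=0$. Moreover, $\|Q^{1/2}(w\otimes u_2\otimes\cdots\otimes u_t)\|\le C\eta$ for all unit $u_i$.*

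*(c) Every unit $x\in V_u$ has $q(x)\le1-\frac12\operatorname{dist}(x,v)^2$.*

*Proof.* (a) Up to a phase, $v=u\cos\varphi+w'\sin\varphi$ with $w'\perp E$ and $0\le\varphi\le\pi/2$. Expand $v^{\otimes t}$ and use $q(u)\le m(u)$ to get
$$\sqrt{m(u)}\le\sqrt{m(u)}\cos\varphi+2^t\eta\sin\varphi .$$
Since $1-\cos\varphi\ge\frac12\sin^2\varphi$, this gives $\sin\varphi\le C\eta$.

(b) The first claim is first-order optimality in the directions $w$ and $iw$. By (a), $w$ is the sum of a vector in $E^\perp$ and a multiple of $u$ of norm at most $C\eta$. This gives the second claim.

(c) Up to a phase, $x=v\cos\varphi+w\sin\varphi$ with $w$ as in (b). Then
$$Q^{1/2}x^{\otimes t}=\cos^t\!\varphi\;Q^{1/2}v^{\otimes t}+y_1+y_2,$$
where $y_1$ collects the terms linear in $w$. By (b), $y_1\perp Q^{1/2}v^{\otimes t}$, $\|y_1\|\le C\eta\sin\varphi$ and $\|y_2\|\le C\eta\sin^2\varphi$. Hence $q(x)\le\cos^2\varphi+C\eta\sin^2\varphi$. ∎

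The next lemma extends (c) from product tensors to all tensors with few defects.

**Lemma 3.2.** *Suppose $m(u)\ge1/2$, and let $v=v_u$. If $\chi\in\mathrm{Sym}^k(V_u)$ is supported on $\mathcal N_v\le\beta k$, then*
$$\langle\chi,H\chi\rangle\le\Big(m(u)+C\sqrt{\Lambda/k}\Big)\|\chi\|^2-\frac{\langle\chi,\mathcal N_v\chi\rangle}{4k}.$$

*Proof.* Let $\chi_n$ be the component with $n$ defects. Let $\chi_{n,i}$ be its part with $i$ defects among the first $t$ particles. By symmetry,
$$\|\chi_{n,0}\|^2\le(1-n/k)\|\chi_n\|^2,\qquad\|\chi_{n,i}\|^2\le\tbinom ti(n/k)^i\|\chi_n\|^2 .$$
The operator $Q\otimes I$ preserves the number $\ell$ of defects among the other particles, so
$$\langle\chi,H\chi\rangle=\sum_{\ell\le\beta k}\ \sum_{i,i'=0}^t\langle\chi_{\ell+i,i},(Q\otimes I)\chi_{\ell+i',i'}\rangle .$$
Put $x_\ell=(\ell+t)/k\le2\beta$ and $z_\ell=\sum_{n=\ell}^{\ell+t}\|\chi_n\|^2$. We bound the terms according to $\{i,i'\}$.

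- $\{0,0\}$ contributes at most $m(u)(1-\ell/k)\|\chi_\ell\|^2$.
- $\{0,1\}$ contributes zero, by Lemma 3.1(b).
- $\{1,1\}$ contributes at most $C\eta^2x_\ell z_\ell$, because $w\mapsto Q^{1/2}(w\otimes v^{\otimes(t-1)})$ has norm at most $C\eta$ on $V_u\cap v^\perp$.
- For $\{0,2\}$, define $b(w,w')=\langle v^{\otimes t},Q(w\otimes w'\otimes v^{\otimes(t-2)})\rangle$ on $V_u\cap v^\perp$, extended by zero. It has $\|b\|_{\rm op}\le C\eta$ and $\|b\|_F\le\|Qv^{\otimes t}\|\le\sqrt\Lambda$. The contribution is at most $C\|\chi_\ell\|\,\|(b\otimes I)\chi_{\ell+2}\|$. By Lemma 2.1 this is at most $C(\eta x_\ell+\sqrt{\Lambda/k})z_\ell$.
- If $i+i'\ge3$, the contribution is at most $C\Lambda x_\ell^{3/2}z_\ell\le C\eta x_\ell z_\ell$.

Finally, $\sum_\ell z_\ell\le C\|\chi\|^2$ and $\sum_\ell x_\ell z_\ell\le C\langle\chi,(\mathcal N_v+1)\chi\rangle/k$. The lemma follows because $m(u)\ge1/2$ and $\eta$ is small. ∎

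### 3.2 The well and its barrier

Let $\mathcal U=\{u:m(u)\ge1-\theta\}$. Every vector lies in some fiber, so some $u_*\in\mathcal U$ has $m(u_*)=1$. Write $v_*=v_{u_*}$. On $\mathrm{Sym}^k(V)$ define
$$W=A_{v_*}^{\otimes k}+\int_{\mathcal U}A_{v_u}^{\otimes k}\,du,\qquad\mathcal P=\mathbf 1[W\ge e^{-2\varepsilon k}].$$
The *well* is the range of $\mathcal P$. It is used only in the analysis.

Let $\mathcal G_u=\mathbf 1[\mathcal N_{v_u}\le\beta k]$ if $m(u)\ge1/2$, and $\mathcal G_u=0$ otherwise.

**Lemma 3.3.** *Every unit vector $\psi$ in the well has $\|\mathbf 1[N_E<k/2]\psi\|\le1/k$, and $\|(I-\mathcal G_u)\psi_u\|\le1/k$ for all $u$.*

*Proof.* We can write $\psi=W\phi$ with $\|\phi\|\le e^{2\varepsilon k}$. So for every operator $T$,
$$\|T\psi\|\le2e^{2\varepsilon k}\sup_{u'\in\mathcal U}\|TA_{v_{u'}}^{\otimes k}\|. \tag{2}$$
Fix $u'\in\mathcal U$ and let $v=v_{u'}$. The condition $N_E<k/2$ implies $\mathcal N_{u'}>k/2$. By (1) and Lemma 3.1(a), $\|\mathbf 1[N_E<k/2]A_v^{\otimes k}\|\le e^{-k/4}$. With (2), this gives the first claim.

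For the second, let $T=(I-\mathcal G_u)g(N_E)P_u^{\otimes k}$. We show that $\|TA_v^{\otimes k}\|\le k^re^{-\theta k/4}$. This suffices by (2), since $2\varepsilon=\theta/8$.

If $\|P_uv\|^2\le1-\theta$, then
$$\|P_uA_v\|^2\le e^{-2}+(1-e^{-2})\|P_uv\|^2\le1-\theta/2,$$
and the bound follows.

Otherwise $x=P_uv/\|P_uv\|$ has $\operatorname{dist}(x,v)\le\sqrt\theta$, so $q(x)\ge1-C\sqrt\theta$. Thus $m(u)\ge1/2$, and Lemma 3.1(c) gives $\operatorname{dist}(v,v_u)\le C\theta^{1/4}\le\beta/12$. The projector $P_u^{\otimes k}$ commutes with $\mathcal N_{v_u}$, and $g(N_E)$ changes this count by at most $r\le\beta k/2$. Hence $T=T\,\mathbf 1[\mathcal N_{v_u}\ge\beta k/2]$. By (1), $\|TA_v^{\otimes k}\|\le k^re^{-\beta k/4}\le k^re^{-\theta k/4}$. ∎

**Lemma 3.4.**

*(a) Some unit vector $\psi$ in the well has $\langle\psi,H\psi\rangle\ge1-\gamma/8$.*

*(b) Every unit vector $\psi$ in the range of $\mathbf 1[e^{-2\varepsilon k}\le W<e^{-\varepsilon k}]$ has $\langle\psi,H\psi\rangle\le1-\gamma$.*

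*(c) Let $\rho$ be a density matrix within $\eta$, in trace norm, of the marginal of a unit vector $\psi$ in the well. Then the span of the top $r$ eigenvectors of $\rho$ contains a unit vector $x$ with $q(x)\ge1/4$.*

*Proof.* (a) Let $y=(I-\mathcal P)v_*^{\otimes k}$. Then
$$\|y\|^4=|\langle y,v_*^{\otimes k}\rangle|^2\le\langle y,Wy\rangle\le e^{-2\varepsilon k}\|y\|^2 .$$
So we may take $\psi$ to be the normalization of $\mathcal Pv_*^{\otimes k}$.

(b) Put $\chi_u=\mathcal G_u\psi_u$. By Lemmas 2.2, 3.2 and 3.3, up to a negligible error,
$$\langle\psi,H\psi\rangle\le\int\Big(m(u)\|\chi_u\|^2-\frac{\langle\chi_u,\mathcal N_{v_u}\chi_u\rangle}{4k}\Big)du .$$
For $u\notin\mathcal U$ the integrand is at most $(1-\theta)\|\chi_u\|^2$. On $\mathcal U$, almost all of the mass has more than $\varepsilon k/4$ defects:
$$\begin{aligned}\int_{\mathcal U}\big\|\mathbf 1[\mathcal N_{v_u}\le\tfrac{\varepsilon k}4]\psi_u\big\|^2du&\le k^{2r}\int_{\mathcal U}\big\|\mathbf 1[\mathcal N_{v_u}\le\tfrac{\varepsilon k}2]\psi\big\|^2du\\&\le k^{2r}e^{\varepsilon k/2}\langle\psi,W\psi\rangle\le k^{2r}e^{-\varepsilon k/2}.\end{aligned}$$
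So $\langle\psi,H\psi\rangle\le1-\varepsilon/16$ up to a negligible error, which is at most $1-\gamma$.

(c) Define $\chi_u$ as in (b). The part of $\chi_u$ whose first particle is a defect has norm at most $\sqrt\beta\|\chi_u\|\le\eta\|\chi_u\|$. By Lemmas 2.2 and 3.3, every subspace $F$ therefore satisfies
$$\Big|\operatorname{tr}\rho P_F-\int\|\chi_u\|^2\|P_Fv_u\|^2du\Big|\le C\eta .$$
Taking $F=V$ gives $\int\|\chi_u\|^2du\ge1-C\eta$. Taking $F=E$ and using Lemma 3.1(a) then gives $\operatorname{tr}\rho P_E\ge1-C\eta$.

Now let $F$ be the span of the top $r$ eigenvectors, so that $\operatorname{tr}\rho P_F\ge\operatorname{tr}\rho P_E$. Some $u$ with $\chi_u\ne0$ has $\|P_Fv_u\|^2\ge1-C\eta$. This $u$ has $q(v_u)\ge1/2$, so $x=P_Fv_u/\|P_Fv_u\|$ works. ∎

### 3.3 Leakage through the barrier

An approximate eigenvector of the compression of $H$ to the well, with high eigenvalue, is an approximate eigenvector of $H$ itself. This persists under small perturbations.

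**Lemma 3.5.** *There is $\Gamma=(\Lambda/\eta)^{O(1)}$ with the following property. Let $B$ be a Hermitian $d\times d$ matrix with $\|B\|\le\gamma/8$, let $O=H+\widehat B$, and let $\lambda\ge1-\gamma/2$. If $\phi$ is in the well, $\|\phi\|\le1$ and $\|\mathcal P(O-\lambda)\phi\|\le\tau$, then*
$$\|(O-\lambda)\phi\|\le\Gamma\big(\tau+e^{-\sqrt k/\Gamma}\big).$$

*Proof.* Each term of $O$ acts on at most $t$ particles. So for every unit $v$,
$$\big\|(A_v^{-1/2})^{\otimes k}\,O\,(A_v^{1/2})^{\otimes k}\big\|\le\Lambda_1:=e^{t/2}(\Lambda+1).$$
Equivalently, $OA_v^{\otimes k}O\preceq\Lambda_1^2A_v^{\otimes k}$. Integrating gives $OWO\preceq\Lambda_1^2W$, and hence
$$\big\|\mathbf 1[W<y]\,O\,\mathbf 1[W\ge y']\big\|\le\Lambda_1\sqrt{y/y'}. \tag{3}$$

Let $J=\lfloor\sqrt k\rfloor$ and $\ell=\varepsilon k/J$. For $0\le j\le J$ put
$$T_j=\mathbf 1[e^{-2\varepsilon k}\le W<e^{-\varepsilon k-j\ell}],\qquad a_j=\|T_j\phi\| .$$
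By Lemma 3.4(b), $T_j(\lambda-O)T_j\succeq\frac38\gamma T_j$. Write
$$\phi=T_{j+1}\phi+(T_j-T_{j+1})\phi+(\mathcal P-T_j)\phi$$
and apply $T_{j+1}(\lambda-O)$. Using (3) on the last term,
$$\tfrac38\gamma\,a_{j+1}\le\tau+\Lambda_1\sqrt{a_j^2-a_{j+1}^2}+\Lambda_1e^{-\ell/2}.$$
With $\Gamma_1=8\Lambda_1/(3\gamma)$ and $\xi=\tau+e^{-\ell/2}$, squaring and rearranging gives
$$a_{j+1}^2\le\xi^2+\Big(1-\frac1{3\Gamma_1^2}\Big)a_j^2 .$$
Therefore $a_{J-1}^2\le3\Gamma_1^2\xi^2+e^{-(J-1)/(3\Gamma_1^2)}$. By (3) once more,
$$\|(I-\mathcal P)O\phi\|\le\Lambda_1a_{J-1}+\Lambda_1e^{-\ell/2}.$$
Since $\ell\ge\varepsilon\sqrt k$, the lemma follows. ∎

## 4 Finding the Well

We now prove Theorem 1.6. A *Gaussian matrix* is a standard Gaussian vector in the real space of Hermitian $d\times d$ matrices, with the Frobenius inner product. It has $\mathbb E\|G\|\le d$. For a large constant $C$, let
$$L=\Big\lceil\frac{Ck\log d}{\eta^2}\Big\rceil,\quad a\in\Big[\frac\gamma{3200d},\frac\gamma{1600d}\Big],\quad h=\frac{\eta a}{C\Gamma L^4d^{3/2}},\quad\tau=\frac{\eta h}{24\sqrt d}.$$

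**Algorithm.**

1. Draw independent Gaussian matrices $G_0,\dots,G_L$. Let $B_0=aG_0$ and $B_j=B_0+hG_j$ for $j\ge1$.
2. Enumerate all sequences $\hat c_1,\dots,\hat c_L$ of multiples of $\tau$ with absolute value at most $2\|Q\|$. For each, compute on $\mathrm{Sym}^k(V)$
$$\Pi_j=\mathbf 1\big[\,|H+\widehat B_j-\hat c_j|\le2\tau\,\big],\qquad\sigma_0=I,\qquad\sigma_j=\Pi_j\sigma_{j-1}\Pi_j .$$
3. For each nonzero $\sigma_j$, take the top $r$ eigenvectors of the marginal of $\sigma_j/\operatorname{tr}\sigma_j$. Evaluate $q$ on a net, of small constant mesh, of the unit sphere in their span.
4. Output the best vector found.

The running time is $O(\Lambda/\tau)^L\,d^{O(k)}\,2^{O(r)}=\exp(\operatorname{poly}(r,\Lambda,\log d))$. The normalization $\mathrm{OPT}=1$ enters only through the scale $a$, for which a factor of $2$ is allowed. So it is enough to try $O(\log2\Lambda)$ scales.

*Proof of Theorem 1.6.* Let $\lambda(B)$ be the top eigenvalue of the compression of $H+\widehat B$ to the well. Let $\psi_0$ be a unit top eigenvector of this compression for $B=B_0$, and let $\rho_0$ be its marginal. Put
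$$c_j=\langle\psi_0,(H+\widehat B_j)\psi_0\rangle=\lambda(B_0)+h\operatorname{tr}\rho_0G_j .$$
We analyze the sequence in which $\hat c_j$ is a multiple of $\tau$ nearest to $c_j$. The spectral window of $\Pi_j$ then contains $[c_j-\tau,c_j+\tau]$ and lies in $[c_j-3\tau,c_j+3\tau]$.

*Step 1: $\psi_0$ survives.* Let $\Delta_j=\lambda(B_j)-c_j\ge0$. The function $f(s)=\mathbb E\lambda(sG)$ is $d$-Lipschitz, and $B_j$ has the law of $\sqrt{a^2+h^2}\,G$. Hence
$$\mathbb E\Delta_j=f\big(\sqrt{a^2+h^2}\big)-f(a)\le\frac{dh^2}{2a}.$$
This is quadratic in $h$, whereas $\tau$ is linear in $h$.

Put $\tau_1=\tau/(8\Gamma L)$. By Markov's inequality and the choice of $h$, with probability at least $0.97$ we have, for all $j\ge1$,
$$\|B_0\|\le\gamma/16,\qquad\|hG_j\|\le\gamma/16,\qquad\Delta_j\le\tau_1/(32L^2).$$
Assume this. Then the algorithm enumerates our sequence, and $c_j\ge1-\gamma/2$ by Lemma 3.4(a).

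Consider the spectral measure of $\psi_0$ for the compression of $H+\widehat B_j$. It has mean $c_j$ and is supported below $c_j+\Delta_j$, so its mean absolute deviation is at most $2\Delta_j$. Let $\phi_j$ be the component of $\psi_0$ with eigenvalues within $\tau_1$ of $c_j$. Then
$$\|\psi_0-\phi_j\|\le\sqrt{2\Delta_j/\tau_1}\le\frac1{4L}.$$
As $1/\tau_1=\operatorname{poly}(d,k,\Lambda)$, our choice of $k$ gives $e^{-\sqrt k/\Gamma}\le\tau_1$. By Lemma 3.5, $\|(H+\widehat B_j-c_j)\phi_j\|\le2\Gamma\tau_1$, so
$$\|(I-\Pi_j)\phi_j\|\le\frac{2\Gamma\tau_1}\tau=\frac1{4L}.$$
Thus $\|\psi_0-\Pi_L\cdots\Pi_1\psi_0\|\le\sum_j\|(I-\Pi_j)\psi_0\|\le1/2$, and
$$\operatorname{tr}\sigma_L=\|\Pi_L\cdots\Pi_1\|_F^2\ge1/4. \tag{4}$$

*Step 2: a wrong marginal loses weight.* Here we do not condition on the event of Step 1. Fix $G_0,\dots,G_{j-1}$, and suppose that the marginal $\rho$ of $\sigma=\sigma_{j-1}/\operatorname{tr}\sigma_{j-1}$ has $\|\rho-\rho_0\|_1>\eta$. Choose a Hermitian $\Theta$ with eigenvalues $\pm1$ and $\operatorname{tr}(\rho-\rho_0)\Theta>\eta$. Put $T=\widehat\Theta-\operatorname{tr}\rho_0\Theta$. Then $\|T\|\le2$ and $\operatorname{tr}\sigma T>\eta$.

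Resample the component of $G_j$ along $\Theta$ to get $G'$, and define $B',c',\Pi'$ from $G'$ as before. Then $\Pi'$ has the same law as $\Pi_j$, and
$$(H+\widehat{B'}-c')-(H+\widehat B_j-c_j)=\frac{h\xi}{\sqrt d}\,T,\qquad\xi\sim N(0,2).$$
With probability at least $1/2$ we have $|\xi|\ge1/2$. In that case, multiplying by $\Pi'$ on the left and $\Pi_j$ on the right gives
$$\|\Pi'T\Pi_j\|\le12\tau\sqrt d/h=\eta/2 .$$
Write $T=\Pi'T\Pi_j+(I-\Pi')T+\Pi'T(I-\Pi_j)$. By Cauchy–Schwarz,
$$\eta<\operatorname{tr}\sigma T\le\frac\eta2+2\sqrt{\operatorname{tr}\sigma(I-\Pi')}+2\sqrt{\operatorname{tr}\sigma(I-\Pi_j)} .$$
So the two traces on the right sum to at least $\eta^2/32$. They have the same expectation, and therefore
$$\mathbb E[\operatorname{tr}\sigma_j\mid G_0,\dots,G_{j-1}]\le(1-\eta^2/128)\operatorname{tr}\sigma_{j-1}.$$

*Step 3: conclusion.* Let $\mathcal E$ be the event that no nonzero $\sigma_j$ has normalized marginal within $\eta$ of $\rho_0$. By Step 2,
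$$\mathbb E[\mathbf 1_{\mathcal E}\operatorname{tr}\sigma_L]\le d^k(1-\eta^2/128)^L\le1/400 .$$
Together with (4), this gives $\Pr(\mathcal E)\le0.04$. Outside $\mathcal E$, Lemma 3.4(c) shows that the algorithm searches a subspace containing a unit vector with $q\ge1/4$. The net then contains one with $q\ge1/8$. ∎

Since $q$ can be evaluated, repetition makes the failure probability exponentially small.

## 5 From Samples to Confined Forms

Let $X$ be an $(r,R)$-model, and let $E$ be the complex span of the values of $Y$. Put $X_0=X-\mathbb EX$ and $Y_0=Y-\mathbb EY$. For a scalar random variable, $\|\cdot\|_j$ is the $L^j$ norm. Let
$$S_j=\max_{\|u\|=1}\|\langle Y_0,u\rangle\|_j .$$
For $j\ge2$, Minkowski's inequality shows that such maxima are the same over real and complex $u$. Orthogonal projections of an $(r,R)$-model are again $(r,R)$-models.

### 5.1 Finding one direction

Define the Appell polynomial $\Phi:\mathbb R^d\to\mathrm{Sym}^t(\mathbb R^d)$ by requiring $\langle\Phi(x),\xi^{\otimes t}\rangle/t!$ to be the degree-$t$ part of the formal power series
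$$e^{\langle\xi,x\rangle}\big/\,\mathbb Ee^{\langle\xi,X\rangle}.$$
Only moments of order at most $t$ are involved. For $t=2$ we have $\Phi(X)=X_0^{\otimes2}-\operatorname{Cov}X$. Let
$$\bar\Phi=\mathbb E[\Phi(X)\mid\omega],\qquad M=\mathbb E\,\Phi(X)\Phi(X)^\top,\qquad\bar M=\mathbb E\,\bar\Phi\bar\Phi^\top .$$
The matrix $M$ may have eigenvalues polynomial in $d$. It dominates $\bar M$, which has small norm and carries the signal. This lets us truncate the spectrum of $M$ without losing the signal.

**Lemma 5.1.** *Suppose $S_t\le A$ for a constant $A$, and $S=S_p$ is sufficiently large in terms of $A$ and $t$. Then:*

*(a) $\|\langle\Phi(X),u_1\otimes\cdots\otimes u_t\rangle\|_2\le C\prod_i\|\langle X_0,u_i\rangle\|_p$ for all $u_i\in\mathbb C^d$.*

*(b) Some unit vector $v$ has $\langle v^{\otimes t},\bar Mv^{\otimes t}\rangle\ge S^p/4$.*

*(c) $\|\bar M\|\le C(rS)^p$, and $\|\bar\Phi\|\le C(R+r)^t$ almost surely.*

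*Proof.* The series defining $\Phi(X)$ is unchanged when $X$ is replaced by $X_0$. So $\langle\Phi(X),u_1\otimes\cdots\otimes u_t\rangle$ is a linear combination of terms
$$\prod_{i\in I_0}\langle X_0,u_i\rangle\ \prod_{l\ge1}\mathbb E\prod_{i\in I_l}\langle X_0,u_i\rangle,\qquad[t]=I_0\sqcup I_1\sqcup\cdots .$$
The coefficients depend only on $t$, and the term $I_0=[t]$ has coefficient $1$. Hölder's inequality gives (a).

For (b), let $v$ be a real unit vector attaining $S$. Substituting $X_0=Y_0+Z$ in the same expansion gives
$$\big\|\langle\Phi(X),v^{\otimes t}\rangle-\langle Y_0,v\rangle^t\big\|_2\le C(A+1)^tS^{t-1}\le S^t/2 .$$
Conditioning on $\omega$ contracts $L^2$ and fixes $\langle Y_0,v\rangle^t$, whose norm is $S^t$. So $\|\langle\bar\Phi,v^{\otimes t}\rangle\|_2\ge S^t/2$.

For (c), let $\Xi_j(\omega)$ be the deviation of the $j$-th conditional cumulant from its fixed tensor. Up to degree $t$, the series $\mathbb E[e^{\langle\xi,X_0\rangle}\mid\omega]$ is a fixed series times
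$$f_\omega(\xi)=\exp\Big(\langle\xi,Y_0\rangle+\sum_{j=2}^t\langle\Xi_j,\xi^{\otimes j}\rangle/j!\Big).$$
The fixed series cancels, so $\bar\Phi/t!$ is the degree-$t$ coefficient tensor of $f_\omega/\mathbb Ef_\omega$. Put $N=\|Y_0\|+r$. The degree-$j$ coefficient of $f_\omega$ has Frobenius norm at most $CN^j$. Hence that of $1/\mathbb Ef_\omega$ has norm at most $C\|N\|_p^j$. This gives $\|\bar\Phi\|\le C(N+\|N\|_p)^t$. Now use $N\le2R+r$, $\|N\|_p\le\sqrt rS+r\le2rS$, and $\|\bar M\|\le\mathbb E\|\bar\Phi\|^2$. ∎

**Lemma 5.2.** *Under the same hypotheses, from $\operatorname{poly}(d,r,R,1/\zeta)$ samples one can compute a matrix $M'$ on $\mathrm{Sym}^t(\mathbb R^d)$ such that, with probability at least $1-\zeta$,*
$$\bar M\preceq M'\preceq2M+2I .$$

The proof is a truncation argument, given in Appendix B.

**Lemma 5.3.** *Under the same hypotheses, one can find a unit vector $x\in\mathbb C^d$ with $\|\langle Y_0,x\rangle\|_p\ge cS$. For failure probability $\zeta$, this takes $\operatorname{poly}(d,r,R,1/\zeta)$ samples and time $\operatorname{poly}(R,1/\zeta)\exp(\operatorname{poly}(r,\log d))$.*

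*Proof.* For $\lambda>0$ let $Q_\lambda=M'(I+M'/\lambda)^{-1}$. Let $\lambda_0=C(rS)^p$ be the bound in Lemma 5.1(c), and suppose $\lambda\in[\lambda_0,2\lambda_0]$. The function $z\mapsto z/(1+z/\lambda)$ is operator monotone, so
$$\tfrac12\bar M\preceq\bar M(I+\bar M/\lambda)^{-1}\preceq Q_\lambda\preceq M'\preceq2M+2I .$$
By Lemma 5.1(b), $\mathrm{OPT}\ge S^p/8$. Hence $\|Q_\lambda\|\le\lambda\le Cr^p\,\mathrm{OPT}$.

If $w\perp E$ is a unit vector, then $\langle X_0,w\rangle=\langle Z,w\rangle$ has $L^p$ norm at most $1$. By Lemma 5.1(a), for unit $u_i$ and large $S$,
$$\|Q_\lambda^{1/2}(w\otimes u_2\otimes\cdots\otimes u_t)\|\le CS^{t-1}\le\eta\sqrt{\mathrm{OPT}} .$$
So $Q_\lambda$ is $(r,Cr^p)$-confined.

Run Theorem 1.6 for every power of two $\lambda$ between $1$ and $2C(2rR)^p$. Keep the output $x$ that maximizes $\langle x^{\otimes t},M'x^{\otimes t}\rangle$. This value is at least $S^p/64$. Lemma 5.1(a) then gives $\|\langle X_0,x\rangle\|_p\ge cS$. The contribution of $Z$ is at most $1$, and $S$ is large. ∎

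### 5.2 Finding all directions

*Proof of Theorem 1.4.* We repeatedly project out a few directions and continue in the orthogonal complement with fresh samples. The output $U$ is the span of everything removed. Projection never increases any $S_j$.

First estimate $\operatorname{Cov}X=\operatorname{Cov}Y+\operatorname{Cov}Z$ to operator-norm error $1$, and remove the top $r$ eigenvectors of the estimate. The $(r+1)$-st eigenvalue of $\operatorname{Cov}X$ is at most $1$, so afterwards $S_2\le\sqrt3$.

Next, for $s=2,\dots,t$, we pass from $S_{2s-2}=O(1)$ to $S_{2s}=O(1)$. Definition 1.3 also holds with $2s$ in place of $p$, and $S_s\le S_{2s-2}$. So Lemma 5.3 applies at order $2s$ as long as $S_{2s}$ exceeds a constant.

Apply it and remove $\operatorname{Re}x$ and $\operatorname{Im}x$. Then $\|Y_0\|^2$ drops by at least $|\langle Y_0,x\rangle|^2$. Since $(y-z)^s\le y^s-z^s$ for $y\ge z\ge0$, the potential $\mathbb E\|Y_0\|^{2s}$ drops by at least
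$$(cS_{2s})^{2s}\ge c^{2s}r^{-s}\,\mathbb E\|Y_0\|^{2s}.$$
The potential starts at most $(2R)^{2s}$ and is always at least $S_{2s}^{2s}$. So $S_{2s}=O(1)$ after $O(r^s\log R)$ rounds. Extra rounds do no harm, and we take $\zeta$ small enough for a union bound. At the end, $\|\langle X_0,u\rangle\|_p\le S_p+1=O(1)$ for every unit $u\perp U$. ∎

### 5.3 Estimation

In both applications we compute $U$ by Theorem 1.4. Conditioning on $\omega$ gives
$$\|\langle Y_0,u\rangle\|_p\le C\qquad\text{for every unit }u\perp U. \tag{5}$$
In $U^\perp$ we use the empirical mean, and in $U$ we search exhaustively, both with fresh samples. Let $\mathcal M$ be a $\frac12$-net of the unit sphere of $U$, of size $2^{O(\dim U)}$.

*Proof of Theorem 1.1.* With $\omega=y$, the samples form an $(r+1,2R)$-model with $Y=\mu+y$. For a unit vector $u\perp U$,
$$\Pr(y=0)\,|\langle\mu-\mathbb EY,u\rangle|=\big|\mathbb E\langle Y_0,u\rangle\mathbf 1_{y\ne0}\big|\le C\delta^{1-1/p}$$
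by (5) and Hölder's inequality. So the empirical mean is accurate in $U^\perp$.

For each $u\in\mathcal M$, the empirical median of $\langle X,u\rangle$ is within $2$ of $\langle\mu,u\rangle$. Clip further samples to the interval of radius $T=4\delta^{-1/p}$ about this median, and average them. The bias is at most
$$\delta(T+2)+(T-2)^{1-p}=O(\delta^{1-1/p}).$$
By Hoeffding's inequality, $\operatorname{poly}(\dim U,1/\delta)$ samples make all of these estimates accurate at once. A linear program then finds a point of $U$ that agrees with each of them to within $O(\delta^{1-1/p})$. Any such point is within $O(\delta^{1-1/p})$ of $P_U\mu$. ∎

*Proof of Theorem 1.2.* With $\omega$ the component label, the mixture is a $(K,R)$-model. By (5), every mean $\mu_j$ has $\|P_{U^\perp}(\mu_j-\mathbb EX)\|\le C\alpha^{-1/p}$. It remains to solve the problem in $U$, so project everything onto $U$.

Let $T=(64/\alpha)^{1/p}$ and take $n=\operatorname{poly}(\dim U,1/\alpha)$ samples. With high probability each component has at least $\alpha n/2$ samples. Moreover, for each $j$ and each $u\in\mathcal M$, at most an $\alpha/32$ fraction of the samples $x$ of component $j$ have $|\langle x-\mu_j,u\rangle|>T$.

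Call a point $z$ *plausible* if the samples can be given weights in $[0,1]$ with total $\alpha n/2$ so that, for every $u\in\mathcal M$, those with $|\langle x-z,u\rangle|>T+1$ have weight at most $\alpha^2n/64$. This is a linear program. Every point within $1$ of a mean is plausible, using uniform weights on that component.

Suppose that $z$ is plausible and $\|z-\mu_j\|>4(T+1)$. Then some $u\in\mathcal M$ has $\langle z-\mu_j,u\rangle>2(T+1)$. So the $n_j$ samples of component $j$ carry weight at most $\alpha n_j/32+\alpha^2n/64$. This cannot hold for all $j$, because $K\le1/\alpha$ and the total weight is $\alpha n/2$. Hence every plausible point is within $4(T+1)$ of a mean.

Test all points of a $1$-net of the ball of radius $R$ in $U$. Output a maximal set of plausible ones at pairwise distance greater than $8(T+1)$. It has at most $K$ points and is within Hausdorff distance $O(T)$ of the means. ∎

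## 6 Conclusion and Open Problems

For low-dimensional shifts and for mixtures with common low-order moments, bounded $p$-th moments can be exploited in quasi-polynomial time without being certified. Hardness of certification therefore need not carry over to estimation. Three questions remain.

- *Can arbitrary outliers be handled?* This is the question of Hopkins and Li. We use the structure of the outliers twice. It confines the large values of the form near a low-dimensional subspace, and it bounds $\|\bar M\|$. Arbitrary outliers can break both properties.
- *Can the components of a mixture have unrelated covariances?* Theorem 1.4 tolerates covariances at polylogarithmic Frobenius distance. Beyond that, the signal may be carried by very large eigenvalues of $M$ and be lost in the truncation.
- *Is polynomial time possible?* We do not know this even for a mixture of two translates, or for Theorem 1.6 with $r=1$ and constant $\Lambda$.

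## A Omitted Proofs from Section 2

*Proof of Lemma 2.1.* By the Takagi factorization,
$$b(w,w')=\sum_is_i\langle e_i,w\rangle\langle e_i,w'\rangle,$$
with $s_i>0$ and orthonormal $e_i\perp v$. Let $a_i$ be the annihilation operator of $e_i$, which acts on $m$ particles as $\sqrt m\,(e_i^*\otimes I)$. Let $n_i=a_i^*a_i$. Then
$$k(k-1)\|(b\otimes I)\chi\|^2=\sum_{i,j}s_is_j\langle a_i^2\chi,a_j^2\chi\rangle .$$
For $i\ne j$ we have $\langle a_i^2\chi,a_j^2\chi\rangle=\langle a_j^*a_i\chi,a_i^*a_j\chi\rangle$ and $\|a_j^*a_i\chi\|^2=\langle\chi,n_i(n_j+1)\chi\rangle$. So the $(i,j)$ term has absolute value at most
$$\tfrac12s_j^2\langle\chi,n_i(n_j+1)\chi\rangle+\tfrac12s_i^2\langle\chi,n_j(n_i+1)\chi\rangle .$$
The same bound holds for $i=j$, since $\|a_i^2\chi\|^2=\langle\chi,n_i(n_i-1)\chi\rangle$. The sum is thus at most $\sum_{i,j}s_j^2\langle\chi,n_i(n_j+1)\chi\rangle$. The operators $n_i$ and $\mathcal N_v$ commute, and $\sum_in_i\preceq\mathcal N_v$. This gives the claim. ∎

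*Proof of Lemma 2.2.* Let $D_j=\binom{j+r-1}{r-1}=\dim\mathrm{Sym}^j(E)$, so that $g(j)^2\le D_j$. By Schur's lemma, $\int(uu^*)^{\otimes j}du$ is $1/D_j$ times the projector onto $\mathrm{Sym}^j(E)$. Hence, for any number $n$ of particles,
$$\int P_u^{\otimes n}du=\frac1{D_j}\quad\text{on symmetric tensors with exactly $j$ particles in }E. \tag{6}$$
Let $\psi^j$ be the component of $\psi$ with $N_E=j$. Then $\int\|\psi_u\|^2du=\sum_jg(j)^2\|\psi^j\|^2/D_j\le1$.

Let $O$ act on the first $t$ particles, and expand both sides of the second claim over pairs $(j,j')$. Only pairs with $|j-j'|\le t$ contribute. If $\min(j,j')<k/3$, both indices are below $k/2$. By (6), each such pair contributes at most $\|O\|\|\psi^j\|\|\psi^{j'}\|$ to either side, for a total of at most $C\|O\|/k^2$.

Now let $j,j'\ge k/3$, and put $P_u'=I^{\otimes t}\otimes P_u^{\otimes(k-t)}$. By (6),
$$\langle\psi^j,O\psi^{j'}\rangle=D_j\int\langle P_u^{\otimes k}\psi^j,OP_u'\psi^{j'}\rangle\,du .$$
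The last $k-t$ particles of $\psi^{j'}$ are symmetric, and at least $j'-t$ of them are in $E$. So (6) also gives
$$\int\|(P_u'-P_u^{\otimes k})\psi^{j'}\|^2du\le\Big(\frac1{D_{j'-t}}-\frac1{D_{j'}}\Big)\|\psi^{j'}\|^2 .$$
The numbers $D_j$, $D_{j'}$, $D_{j'-t}$ and $g(j)g(j')$ agree up to a factor $1+O(r^2/k)$. By Cauchy–Schwarz, replacing $P_u'$ by $P_u^{\otimes k}$ and $D_j$ by $g(j)g(j')$ changes the term by at most $C\|O\|(r/\sqrt k)\|\psi^j\|\|\psi^{j'}\|$. Summing over the pairs finishes the proof. ∎

## B Omitted Proof from Section 5

*Proof of Lemma 5.2.* Below, $\mathrm{poly}$ denotes a fixed polynomial in $d,r,R$, and $\xi>0$ is a sufficiently small inverse polynomial.

We have $\mathbb E\|X\|^p\le(R+\sqrt d)^p$. By Chebyshev's inequality, polynomially many samples estimate the moment tensors of order at most $t$ to Frobenius error $\xi$, except with probability $\zeta/2$. The coefficients of $\Phi$ are polynomials in these moments. So the plug-in polynomial $\hat\Phi$ satisfies
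$$\|\hat\Phi(x)-\Phi(x)\|\le\mathrm{poly}\cdot\xi\,(1+\|x\|)^t .$$

Fix such a $\hat\Phi$, and let $\Psi=\hat\Phi(X)\mathbf 1[\|X\|\le1/\xi]$. For a unit tensor $a$,
$$\|\langle\Psi,a\rangle\|_2\le\|\langle\Phi(X),a\rangle\|_2+\mathrm{poly}\cdot\xi .$$
Hence $\mathbb E\Psi\Psi^\top\preceq2M+I/2$.

By Cauchy–Schwarz and Markov's inequality, $\mathbb E\|\Psi-\Phi(X)\|\le\mathrm{poly}\cdot\xi$. Let $f=\langle\bar\Phi,a\rangle$. Then $|f|\le\mathrm{poly}$ by Lemma 5.1(c), and $\mathbb Ef\langle\Phi(X),a\rangle=\mathbb Ef^2$. So
$$\mathbb E\langle\Psi,a\rangle^2\ge2\,\mathbb Ef\langle\Psi,a\rangle-\mathbb Ef^2\ge\mathbb Ef^2-\mathrm{poly}\cdot\xi .$$
Hence $\mathbb E\Psi\Psi^\top\succeq\bar M-I/2$.

Finally, $\Psi$ is polynomially bounded. So a fresh empirical estimate $\hat M$ of $\mathbb E\Psi\Psi^\top$ has operator-norm error at most $1/2$, except with probability $\zeta/2$. Take $M'=\hat M+I$. ∎
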